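\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\RS}{\mathcal{R}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\newcommand{\df}[1]{{\bf #1}}

\title{A bound for simplicial arrangements of rank greater than three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cuntz gave a computer-free proof that each rank greater than two admits only finitely many irreducible crystallographic arrangements. We show that from rank four on, no integrality assumption is needed: in each such rank there are only finitely many combinatorial types of irreducible simplicial arrangements. In rank four this was conjectured by Gr\"unbaum and Shephard. We also prove that an irreducible simplicial arrangement of sufficiently large rank $r$ is of type $A_r$ or lies between the arrangements of types $D_r$ and $B_r$. Hence the total number of sporadic simplicial arrangements of rank greater than three is finite.
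\end{abstract}

\maketitle

\section{Introduction}

A finite set of linear hyperplanes in $\RR^r$ is called a simplicial arrangement if each of its chambers is a cone over a simplex. The standard examples are the reflection arrangement of type $A_r$ and the arrangements
\[ \Ac_r^k=\{\ker(x_i\pm x_j)\mid 1\le i<j\le r\}\cup\{\ker x_i\mid 1\le i\le k\},\qquad 0\le k\le r, \]
which lead from type $D_r$ to type $B_r$. We call these arrangements and their images under linear isomorphisms \df{classical}. In rank three, Gr\"unbaum's catalogue \cite{Gr} contains two infinite series of irreducible simplicial arrangements, coming from regular polygons, and many sporadic ones; see \cite{PT} and \cite{Si} for recent progress. For rank four, Gr\"unbaum and Shephard \cite{GS} conjectured that there are only finitely many irreducible simplicial arrangements, and the same has been expected in each higher rank, cf.\ \cite[Introduction and Conjecture 1]{Ge}.

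So far, this was known only under additional assumptions. Cuntz and M\"ucksch \cite{CM} classified the supersolvable simplicial arrangements. Geis \cite{Ge} proved finiteness for those of rank four which are simply laced and whose characteristic polynomial splits over $\RR$. The crystallographic arrangements, which are defined by an integrality condition on the normal vectors, were classified by Cuntz and Heckenberger \cite{CH} with the help of a computer. Later, Cuntz found a direct proof of the following consequence.

\begin{theor}[\cite{Cu}]\label{cuntz}
For each $r>2$, the number of equivalence classes of irreducible crystallographic arrangements of rank $r$ is finite.
\end{theor}

His proof bounds the Cartan entries and then reduces the roots modulo an integer, so it depends on the lattice throughout. Our first result removes the lattice. Two arrangements have the same \df{combinatorial type} if their posets of faces are isomorphic.

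\begin{theor}[Theorem \ref{main1}]\label{intro1}
There is a constant $M$ such that every irreducible simplicial arrangement of rank $r>3$ has at most $M^{r-1}$ hyperplanes. In particular, there are only finitely many combinatorial types of such arrangements in each rank $r>3$.
\end{theor}

This proves the conjecture of Gr\"unbaum and Shephard. The range $r>3$ is best possible because of the infinite series in rank three. Our second result is a complete classification in all but finitely many ranks.

\begin{theor}[Theorem \ref{main2}]\label{intro2}
Every irreducible simplicial arrangement of rank at least $M^{16}+8$ is classical. Hence, in all ranks greater than three taken together, there are only finitely many combinatorial types of non-classical irreducible simplicial arrangements.
\end{theor}

Thus in large rank the crystallographic property is a consequence of simpliciality. We use no computer and no previous classification. We do not obtain a useful numerical value for $M$, and the finiteness of the number of sporadic arrangements in rank three remains open.

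The main step is rank four, where we view the $n$ hyperplanes as points of the dual projective space. For large $n$ they contain about $n^3$ complete quadrilaterals. These produce an approximate group of homotheties, and thereby a point $z$ such that a positive proportion of our points lie on rich lines through $z$. In a simplicial arrangement, however, a rich line forces large convex polygons, and these contradict the theorem of Szemer\'edi and Trotter.

Apart from the Sylvester--Gallai theorem, the results which we quote are stated in Section \ref{sec:roots} and in Theorems \ref{incidence} and \ref{approx}. Section \ref{sec:local} deals with localizations and Section \ref{sec:quad} with complete quadrilaterals in arbitrary point sets. Section \ref{sec:class} provides criteria for an arrangement to be classical. Theorems \ref{intro1} and \ref{intro2} are proved in Section \ref{sec:bounds}.

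\section{Roots and Coxeter graphs}\label{sec:roots}

Let $\Ac$ be a simplicial arrangement in $V=\RR^r$; the number $r$ is its \df{rank}.

\begin{defin}
A \df{root} is a form $\alpha\in V^*$ with $\ker\alpha\in\Ac$. Roots are always counted up to scalars, so they form a set $\RS\subseteq\PP(V^*)$ of $|\Ac|$ points. A \df{flat} is a subspace $U\le V^*$ spanned by roots, and $n(U)$ is the number of roots in $U$. Flats of dimension two and three are \df{lines} and \df{planes}.

The \df{localization} $\Ac_U$ is the arrangement in $U^*=V/U^\perp$ given by the roots in $U$. The \df{restriction} $\Ac/U$ is the arrangement in $U^\perp$ whose roots are the nonzero images of roots in $V^*/U$.

A flat $U\ne0$ is \df{irreducible} if there is no decomposition $U=U_1\oplus U_2$ with $U_1,U_2\neq0$ such that all roots of $U$ lie in $U_1\cup U_2$. We call $\Ac$ irreducible if $V^*$ is.
\end{defin}

In such a decomposition, each irreducible flat contained in $U$ lies in one of the summands. This gives the following facts, which we use without further mention.
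\begin{itemize}
\item A line is irreducible if and only if it has at least three roots.
\item The sum of two irreducible flats with a common root is irreducible.
\item A plane containing two irreducible lines is irreducible.
\item If $Y\subset F$ are flats, $\dim F=\dim Y+1$ and $Y$ is irreducible, then $F$ is irreducible if and only if it has at least two roots outside $Y$.
\end{itemize}

Write a chamber as $K=\{\alpha_1>0,\ldots,\alpha_r>0\}$. We call $\alpha_1,\ldots,\alpha_r$ its \df{simple roots}. The chamber adjacent to $K$ along $\ker\alpha_i$ has the simple roots
\begin{equation}\label{cross}
-\alpha_i\quad\text{and}\quad \alpha_j+\mu_{i,j}\alpha_i\quad(j\ne i),
\end{equation}
where $\mu_{i,j}\ge0$, and $\mu_{i,j}>0$ if and only if the line $\spn{\alpha_i,\alpha_j}$ is irreducible (cf.\ \cite[Section 2]{Cu}, \cite[Section 2]{CM}). The \df{Coxeter graph} $\Gamma(K)$ has the simple roots as vertices, two of them being adjacent if they span an irreducible line. A connected subgraph spans an irreducible flat.

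\begin{propo}[{\cite[Lemmas 2.17, 3.5, 3.11]{CM}}]\label{basic}
All localizations and restrictions of $\Ac$ are simplicial. If $\Ac$ is irreducible, then $\Gamma(K)$ is connected for every chamber $K$, and $\Ac/U$ is irreducible for every flat $U\ne V^*$.
\end{propo}

\section{Localizations}\label{sec:local}

\subsection{Localizations of corank one}

\begin{defin}
Let $Y$ be a flat of dimension $r-1\ge1$ and $x\in V^*\setminus Y$. The \df{slice} of $\Ac$ over $Y$ is
\[ S:=\{s\in Y\mid x+s\text{ is a root}\}, \]
and $\Pi:=\conv S$ is the \df{polytope} of $\Ac$ over $Y$. Another choice of $x$ only translates and rescales these sets. For $v\in Y^*$, let $\Pi^v$ be the face of $\Pi$ on which $s\mapsto s(v)$ is minimal.
\end{defin}

\begin{lemma}\label{slice}
Let $C$ be a chamber of $\Ac_Y$.
\begin{enumerate}
\item There is a vertex $s_C$ of $\Pi$ with $\Pi^v=\{s_C\}$ for all $v\in C$. The simple roots of $C$ together with $x+s_C$ are the simple roots of a chamber $K_C$ of $\Ac$.
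\item Let $C'$ be adjacent to $C$ along the simple root $\alpha$. Then $s_{C'}-s_C\in\RR_{\ge0}\alpha$, and $s_{C'}\ne s_C$ if and only if $\alpha$ and $x+s_C$ are adjacent in $\Gamma(K_C)$. If $\Ac$ is irreducible, this happens for at least one $\alpha$.
\item Every edge of $\Pi$ is parallel to a root. Hence the affine hull of every face is a translate of a flat.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $V$ with $Y^*\times\RR$ so that $x$ is the last coordinate. Then
\[ K_C:=\{(v,t)\mid v\in C,\ t+s(v)>0\text{ for all }s\in S\} \]
is a chamber. The $r-1$ walls of $C$ give walls of $K_C$, so there is exactly one further wall $\ker(x+s_C)$. Thus $s_C(v)\le s(v)$ for all $s\in S$ and $v\in C$. As $C$ is open, the inequality is strict for $s\neq s_C$. This proves (1). Since $K_{C'}$ is adjacent to $K_C$, (2) follows from \eqref{cross} and Proposition \ref{basic}. By (1), the normal cone of an edge meets no chamber of $\Ac_Y$. Having codimension one, it spans a hyperplane of $\Ac_Y$, and (3) follows.
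\end{proof}

In particular, the normal cone of a vertex $s$ is the union of the closed chambers $\overline C$ with $s_C=s$, and all normal cones of $\Pi$ are unions of faces of $\Ac_Y$.

\subsection{Rank three}

\begin{defin}
Let $E$ be a real vector space. A \df{complete quadrilateral} in $\PP(E)$ is a family of six points $p_{ij}=p_{ji}=[w_i-w_j]$, $0\le i<j\le3$, where $w_0,\ldots,w_3\in E$ are affinely independent. Its four \df{sides} are the projective lines through the triples $p_{ij},p_{jl},p_{il}$.
\end{defin}

Part (1) of the next lemma is known. It is the dual form of the description of the star of a vertex in \cite[Section 2]{PT}, and its crystallographic case is a key step in \cite[Section 4]{Cu}.

\begin{lemma}\label{three}
Let $\Ac$ be irreducible of rank three.
\begin{enumerate}
\item The polytope over a line $L$ has at least $n(L)$ vertices. Thus there are $n(L)$ roots outside $L$ no three of which are collinear, and $n(L)\le|\Ac|/2$.
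\item The set $\RS$ contains a complete quadrilateral.
\item Every root lies on at least two irreducible lines.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The arrangement $\Ac_L$ has $2n(L)$ chambers. Those with a given value of $s_C$ fill a convex cone, so they are consecutive. By Lemma \ref{slice}\,(2) there are at most two of them.

(2) By the Sylvester--Gallai theorem, some line $L$ has only two roots $\alpha,\beta$. Let $C=\{\alpha>0,\beta>0\}$ and $\gamma:=x+s_C$. Since $\Gamma(K_C)$ is connected, $\gamma$ is adjacent to both $\alpha$ and $\beta$. So $\Pi$ is two-dimensional, and by Lemma \ref{slice}\,(3) it is a parallelogram. After rescaling $\alpha$ and $\beta$ we get the roots $\alpha,\beta,\gamma,\gamma+\alpha,\gamma+\beta,\gamma+\alpha+\beta$. They are the differences of $0$, $\alpha$, $\alpha+\gamma$, $\alpha+\gamma+\beta$.

(3) The lines through a root $\beta$ correspond to the hyperplanes of the irreducible arrangement $\Ac/\spn\beta$ of rank two. So there are at least three of them, and they are cyclically ordered. Two consecutive ones are of the form $\spn{\beta,\alpha}$, $\spn{\beta,\alpha'}$, where $\beta,\alpha,\alpha'$ are the simple roots of a chamber. Its Coxeter graph is connected, so one of any two consecutive lines is irreducible.
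\end{proof}

Part (3) extends to arbitrary rank:

\begin{lemma}\label{span}
Let $\Ac$ be irreducible of rank $r\ge2$. Then the irreducible lines through any root $\beta$ span $V^*$. Consequently:
\begin{enumerate}
\item For each irreducible flat $Y$ there are roots $x_1,\ldots,x_k$ which form a basis of $V^*$ modulo $Y$ and for which all $Y+\spn{x_i}$ are irreducible.
\item If $S$ is the slice over a flat $Y$ of dimension $r-1$, then each root in $Y$ is proportional to a difference of two points of $S$. In particular, $S$ affinely spans $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=2$ being trivial. As $\beta$ is a simple root of some chamber, it lies on an irreducible line $L$. Apply the induction hypothesis to $\Ac/\spn\beta$ and its root $L/\spn\beta$: the planes $P\supset L$ for which $P/\spn\beta$ is irreducible span $V^*$. Such a plane has at least two roots outside $L$ and is therefore irreducible. By Lemma \ref{three}\,(3), it is spanned by irreducible lines through $\beta$.

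Finally, an irreducible line through a root $\beta\in Y$ which is not contained in $Y$ has two roots outside $Y$. This gives (1) and (2).
\end{proof}

By (1), any two nested irreducible flats are joined by a chain of irreducible flats of all intermediate dimensions.

\subsection{Localizations in rank four}

In this subsection, $\Ac$ is irreducible of rank four and $n:=|\Ac|$. All constants implied by $O$ and $\Omega$ are absolute. We need two theorems on planar point sets, which hold in any dimension by generic projection.

\begin{theor}\label{incidence}
Consider a set of $p$ points in a real projective space.
\begin{enumerate}
\item {\rm(Szemer\'edi--Trotter \cite{ST})} For $m\ge2$, the number of lines containing at least $m$ of the points is $O(p^2/m^3+p/m)$.
\item {\rm(Beck \cite{Be})} If no line contains more than $p/2$ of the points, then they span $\Omega(p^2)$ lines.
\end{enumerate}
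\end{theor}

\begin{propo}\label{sqrt}
Every flat $Y\ne V^*$ contains $O(\sqrt n)$ roots.
\end{propo}

\begin{proof}
An irreducible line lies in an irreducible plane, and the roots of a reducible plane lie on a line with one exception. So we may assume that $Y$ is an irreducible plane. Put $k:=n(Y)$. By Lemma \ref{three}\,(1) and Beck's theorem, $Y$ contains $\Omega(k^2)$ lines. Hence $\Ac_Y$ has $\Omega(k^2)$ rays and $\Omega(k^2)$ chambers.

Let $S$ and $\Pi$ be the slice and the polytope over $Y$. Call the two-dimensional face between adjacent chambers $C,C'$ of $\Ac_Y$ \emph{bent} if $s_C\ne s_{C'}$. In this case $e=[s_C,s_{C'}]$ is an edge of $\Pi$, and the face lies in its normal cone $N_e$. Each chamber has a bent face by Lemma \ref{slice}\,(2), so there are $\Omega(k^2)$ bent faces.

We claim that $N_e$ contains at most two of them. Otherwise, since $N_e$ is a two-dimensional convex cone, some bent face has both of its rays in the relative interior of $N_e$. Let $C$ be a chamber next to this face and $\alpha$ the simple root of $C$ vanishing on it. Since $Y$ is irreducible, $\alpha$ has a neighbour $\beta$ in $\Gamma(C)$. Put $L:=\spn{\alpha,\beta}$, and let $v$ span the ray of $\overline C$ on which $L$ vanishes. Then $v$ lies in the relative interior of $N_e$, so
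\[ e=\Pi^v=\conv\big(S\cap(s_C+L)\big). \]
The right hand side is, up to translation, the polytope over $L$ of the plane $L+\spn{x+s_C}$. This plane is irreducible, because $\alpha$ is adjacent to $\beta$ and to $x+s_C$. By Lemma \ref{three}\,(1) the edge $e$ has at least $n(L)\ge3$ vertices, which is absurd.

Thus $\Pi$ has $\Omega(k^2)$ edges. By Euler's formula it has $\Omega(k^2)$ vertices, whence $n=\Omega(k^2)$.
\end{proof}

\begin{propo}\label{many}
There are absolute constants $\varepsilon>0$ and $k$ such that for all sufficiently large $n$, the set $\RS$ contains at least $\varepsilon n^3$ complete quadrilaterals whose sides have at most $k$ roots each.
\end{propo}

\begin{proof}
By Proposition \ref{sqrt} and Beck's theorem there are $\Omega(n^2)$ lines. Hence $\Omega(n)$ roots $\beta$ satisfy $|\Ac/\spn\beta|=\Omega(n)$. The lines of such a restriction have $O(\sqrt n)$ roots, so by Beck's theorem it has $\Omega(n^2)$ rays and thus $\Omega(n^2)$ chambers. These chambers are facets of chambers of $\Ac$. Therefore $\Ac$ has $\Omega(n^3)$ chambers.

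Each chamber $K$ has three simple roots which form a connected subgraph of $\Gamma(K)$. They span an irreducible plane $Y$, and $K=\pm K_C$ for one of the at most $n(Y)^2$ chambers $C$ of $\Ac_Y$. On the other hand, by Lemma \ref{three}\,(1), an irreducible plane $Y$ is spanned by at least $n(Y)^3/4$ ordered triples of roots. Summing over all irreducible planes we obtain
\[ \sum_Y n(Y)^2\ge cn^3\qquad\text{and}\qquad\sum_Y n(Y)^3\le4n^3 \]
with an absolute constant $c>0$. Let $k:=\lceil 8/c\rceil$. The planes with $n(Y)>k$ contribute at most $cn^3/2$ to the first sum. So at least $cn^3/(2k^2)$ irreducible planes have at most $k$ roots. Each of them is spanned by a complete quadrilateral by Lemma \ref{three}\,(2).
\end{proof}

\begin{propo}\label{few}
Let $z\in\PP(V^*)$ be any point and $N\ge4$. The lines through $z$ with at least $N$ roots contain $O(n/\sqrt N)$ roots altogether.
\end{propo}

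\begin{proof}
For $m\ge4$, let $\Lc$ be the set of lines $L$ through $z$ with $m\le n(L)<2m$, and $\ell:=|\Lc|$. It suffices to show that $\ell m=O(n/\sqrt m)$ and to sum over $m=N,2N,4N,\ldots$ We may assume $\ell>0$, so that $m=O(\sqrt n)$.

The projection from $z$ maps $\RS\setminus\{z\}$ onto a set $\RS'$ of at most $n$ points in a projective plane, and it maps $\Lc$ to $\ell$ of these points. If more than $\ell/2$ of the latter are collinear, then some proper flat has at least $\ell(m-1)/2$ roots. Proposition \ref{sqrt} then gives $\ell m=O(\sqrt n)$, which is enough.

Otherwise the $\ell$ points span $\Omega(\ell^2)$ lines. Each of these is the image of a plane $P$ containing two members of $\Lc$, so $P$ is irreducible. By Lemma \ref{three}\,(1), $P$ contains $m$ roots different from $z$ no three of which are collinear. Hence the image of $P$ contains at least $m/2$ points of $\RS'$. The Szemer\'edi--Trotter theorem yields
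\[ \ell^2=O(n^2/m^3+n/m)=O(n^2/m^3).\qedhere \]
\end{proof}

\section{Complete quadrilaterals}\label{sec:quad}

We now show that Propositions \ref{many} and \ref{few} are incompatible for large $n$. The idea that many collinearities come from a group is familiar from \cite{ES} and \cite{GT}. A complete quadrilateral may be read as an instance of the associative law, and Gowers and Long \cite{GL} studied partial operations with cubically many such instances. In our linear situation the group can be written down directly.

A finite subset $H$ of a group is a \df{$\kappa$-approximate group} if $1\in H=H^{-1}$ and $H^2$ is covered by at most $\kappa$ left translates of $H$. Then $|H^j|\le\kappa^{j-1}|H|$ for all $j\ge1$.

\begin{theor}\label{approx}
The following hold in every group, with constants independent of the group.
\begin{enumerate}
\item {\rm(Balog--Szemer\'edi--Gowers theorem, Tao \cite[Thm.\ 5.4]{Ta})} For each $c>0$ there is a $\kappa$ with the following property. If $T$ is a finite nonempty set and $g_1g_2=g_3g_4$ has at least $c|T|^3$ solutions in $T$, then there are a $\kappa$-approximate group $H$ and an element $a$ with $|H|\le\kappa|T|$ and $|T\cap aH|\ge|T|/\kappa$.
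\item {\rm(Sanders \cite[Thm.\ 1.2]{Sa})} For each $\kappa$ and $q\in\NN$ there is a $c'>0$ such that for every $\kappa$-approximate group $H$ there is a set $X=X^{-1}\ni1$ with $X^q\subseteq H^4$ and $|X|\ge c'|H|$.
\end{enumerate}
\end{theor}

A \df{homothety} of a real vector space $E$ is a map $y\mapsto\rho y+w$ with $w\in E$ and \df{ratio} $\rho\in\RR^\times$. The homotheties form a group $G$.

For the rest of this section, fix $\varepsilon>0$ and $k\in\NN$. Let $\RS\subseteq\PP(E)$ be any set of $n$ points which contains at least $\varepsilon n^3$ complete quadrilaterals whose sides have at most $k$ points of $\RS$ each. Only quadrilaterals with this property will be considered. Implied constants depend only on $\varepsilon$ and $k$.

\begin{lemma}\label{group}
There is a set $T\subseteq G$ such that
\begin{enumerate}
\item $\pi(g):=[g(0)]$ defines a map $T\to\RS$ whose fibres have at most $3k^2$ elements,
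\item there are $\Omega(n^2)$ pairs $(g,g')\in T\times T$ with $gg'\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\tau=(p_{01},p_{12},p_{02})$ the \emph{base} of a quadrilateral, and call the quadrilateral an \emph{extension} of $\tau$. There are at most $kn^2$ bases. For $i\in\{0,1,2\}$, a base has at most $k^2$ extensions with a prescribed point $p_{i3}$, since each of the two other points $p_{j3}$ lies on the side through $p_{ij}$ and $p_{i3}$. In particular, a base has at most $k^2n$ extensions. It follows that $\Omega(n^2)$ bases have $\Omega(n)$ extensions, and for such a base and each $i$, the point $p_{i3}$ takes $\Omega(n)$ values.

Choose three points $[c_0],[c_1],[c_2]\in\RS$ uniformly and independently. With probability $\Omega(1)$, a base as above has for each $i\in\{0,1,2\}$ an extension $Q_i$ with $p_{i3}=[c_i]$. So we may fix vectors $c_0,c_1,c_2$ for which the set $\Tc$ of bases admitting such $Q_0,Q_1,Q_2$ has $\Omega(n^2)$ elements.

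Let $\tau\in\Tc$ and write $p_{ij}=[w_i-w_j]$ for $0\le i<j\le2$. Two triangles with parallel corresponding sides differ by a homothety. Hence $Q_i$ is given by $w_0,w_1,w_2$ and a fourth vector $w_i+\lambda_ic_i$ with $\lambda_i\ne0$. For distinct $i,j\in\{0,1,2\}$ put
\[ h_i(y):=\lambda_iy+w_i,\qquad g_{ij}:=h_i^{-1}h_j,\qquad u_{ij}:=g_{ij}(0)=\frac{w_j-w_i}{\lambda_i}. \]
Then $[u_{ij}]=p_{ij}$, and $[u_{ij}-c_i]$ is the point $p_{j3}$ of $Q_i$. The latter is one of the at most $k$ points of $\RS$ on the line through $p_{ij}$ and $[c_i]$. As $u_{ij}$ and $c_i$ are linearly independent, the points $[u_{ij}]$ and $[u_{ij}-c_i]$ determine $u_{ij}$. So if $\tau$ varies and $p_{ij}$ is fixed, then $u_{ij}$ takes at most $k$ values, and so does $u_{ji}$. The homothety $g_{ij}$ is determined by $g_{ij}(0)=u_{ij}$ and $g_{ij}(u_{ji})=0$, hence it takes at most $k^2$ values.

Let $T$ consist of the elements $g_{01},g_{12},g_{02}$ for all $\tau\in\Tc$. We have shown (1). Claim (2) holds because $g_{01}g_{12}=g_{02}$ and because the pair $(g_{01},g_{12})$ determines $\tau$.
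\end{proof}

\begin{propo}\label{rich}
There is a $\delta=\delta(\varepsilon,k)>0$ with the following property. For every $N$, if $n$ is sufficiently large in terms of $\varepsilon,k,N$, then there is a point $z\in\PP(E)$ such that at least $\delta n$ points of $\RS$ lie on lines through $z$ containing at least $N$ points of $\RS$.
\end{propo}

\begin{proof}
Let $T$ be as in Lemma \ref{group}; its size is both $O(n)$ and $\Omega(n)$. By the Cauchy--Schwarz inequality, $g_1g_2=g_3g_4$ has $\Omega(n^4/|T|)=\Omega(|T|^3)$ solutions in $T$. Theorem \ref{approx}\,(1) gives an $O(1)$-approximate group $H$ and $a\in G$ such that $T':=T\cap aH$ satisfies
\[ |T'|=\Omega(n)\qquad\text{and}\qquad|aH^5|=O(n). \]
In particular $|\pi(T')|\ge2\delta n$ for some $\delta=\delta(\varepsilon,k)>0$.

Let $G_0$ be the stabilizer of $0$ in $G$. A coset $gG_0$ contains at most $3k^2$ elements of $T'$, so $T'$ meets $\Omega(n)$ such cosets. Since $T'(H^4\cap G_0)\subseteq aH^5$, we get $|H^4\cap G_0|=O(1)$.

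Let $q\in\NN$. By Theorem \ref{approx}\,(2) there is a set $X\ni1$ with $X^{2q}\subseteq H^4$ and $|X|\ge c'n$, where $c'=c'(\varepsilon,k,q)>0$. At least half of the elements of $X$ have ratios of the same sign, so $X^2$ has at least $|X|/2$ elements of positive ratio. For large $n$, one of them, say $t$, is not in $G_0$. If $\rho$ is its ratio, then $t^j(0)=(1+\rho+\dots+\rho^{j-1})t(0)\ne0$ for $j\ge1$. Thus $t$ has infinite order. Moreover, $t$ preserves $\RR t(0)$, and $t,\ldots,t^q\in H^4$. Put $z:=[t(0)]$.

For $g\in T'$, the coset $\{gt^j\mid j\in\ZZ\}$ contains at least $q$ elements of $aH^5$. Hence $T'$ is covered by $O(n/q)$ such cosets. As $g$ is a homothety,
\[ gt^j(0)\in g(0)+\RR t(0)\qquad\text{for all }j\in\ZZ. \]
Therefore $\pi(T')$ is covered by $O(n/q)$ lines through $z$. Those which have fewer than $N$ points of $\RS$ cover $O(Nn/q)$ points. This is at most $\delta n$ for a suitable $q=q(\varepsilon,k,N)$.
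\end{proof}

\section{Classical arrangements}\label{sec:class}

This section is needed only for Theorem \ref{intro2}. Again, $\Ac$ is a simplicial arrangement.

\begin{defin}
A flat $Y$ of dimension $h$ is of \df{type $A$} if its roots are the differences of affinely independent vectors $e_0,\ldots,e_h\in Y$. It is of \df{type $BD$} if $h\ge3$ and $Y$ has a basis $e_1,\ldots,e_h$ such that its roots are all the $e_i\pm e_j$ with $i\ne j$ and some (possibly none) of the $e_i$. In both cases we call $(e_i)$ a \df{frame} of $Y$.
\end{defin}

\subsection{Forks}

\begin{defin}
A \df{fork} $(Y,x_1,x_2)$ consists of an irreducible flat $Y$ and forms $x_1,x_2\in V^*$, linearly independent modulo $Y$, such that $Y+\spn{x_1}$ and $Y+\spn{x_2}$ are irreducible flats. We write $S_i:=\{s\in Y\mid x_i+s\text{ is a root}\}$ for their slices. A \df{bridge} is a root of $Y+\spn{x_1,x_2}$ which lies in neither of these two flats.
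\end{defin}

The flat $F=Y+\spn{x_1,x_2}$ is irreducible. By Proposition \ref{basic} so is $F/Y$, hence \emph{every fork has a bridge}. Similarly, for a flat $W\subsetneq Y$ we obtain a fork $(Y/W,x_1,x_2)$ in $\Ac/W$, whose slices and bridges are the images of the given ones.

\begin{lemma}\label{fork1}
Let $(Y,x_1,x_2)$ be a fork with $\dim Y=1$.
\begin{enumerate}
\item If there is only one bridge, then $|S_1|=2$.
\item If the bridges are $x_1\pm x_2$, then $S_1=\{\pm b\}$ or $S_1=\{0,\pm b\}$ for some $b\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The line $L=Y+\spn{x_1}$ has $|S_1|+1$ roots. The polytope of $F$ over $L$ has at most two vertices in $S_2$ and at most one further vertex for each bridge. By Lemma \ref{three}\,(1) we get (1), and $|S_1|\le3$ in case (2).

In case (2) the polytope is $\conv(S_2\cup\{\pm x_1\})$. Identify $Y=\RR\beta$ with $\RR$, and let $a<b$ be the extreme points of $S_2$. If $a\ge0$, the polytope is a triangle whose edges give the roots $x_1$ and $x_1\pm b\beta$. Then $n(L)\ge4$, contrary to Lemma \ref{three}\,(1). The case $b\le0$ is excluded in the same way. So $a<0<b$, and the four edges give $\pm a,\pm b\in S_1$, whence $a=-b$. By symmetry, the extreme points of $S_1$ lie in $S_2$. Thus each $S_i$ consists of $\pm b$ and at most one point in between.

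Suppose that $c\in S_1$ and $0<|c|<b$. Consider the affine plane $\{\beta=1\}$ in $F^*$ with coordinates $x_1,x_2$. The lines $x_1=\pm x_2$, the line $x_1=-c$, and one of the lines $x_1=\pm b$ bound a trapezoid. At most one line of $\Ac_F$ meets its interior, and $x_2$ is constant on this line. So it is not a diagonal of the trapezoid, and some chamber has more than three walls, a contradiction.
\end{proof}

\begin{propo}\label{fork}
Let $(Y,x_1,x_2)$ be a fork and $h:=\dim Y$.
\begin{enumerate}
\item If there is only one bridge, then $S_1$ is an affine basis of $Y$, and $Y$ is of type $A$.
\item If the bridges are $x_1\pm x_2$ and $h\ge3$, then $Y$ is of type $BD$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $W\subset Y$ be an irreducible flat. By Lemma \ref{span}\,(2), some coset $t+W$ contains two points of $S_2$, and some coset contains two points of $S_1$. If $s+W$ is any coset with at least two points of $S_1$, then $(W,x_1+s,x_2+t)$ is a fork. It has a bridge, and its bridges are bridges of $(Y,x_1,x_2)$. Moreover, for either sign,
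\begin{equation}\label{coset}
x_1\pm x_2\in W+\spn{x_1+s,x_2+t}\quad\Longleftrightarrow\quad s\pm t\in W.
\end{equation}

(1) After rescaling $x_1,x_2$ and adding elements of $Y$, the bridge is $x_1-x_2$. We prove $|S_1|=h+1$ by induction, starting from Lemma \ref{fork1}\,(1). For $h>1$ choose $W$ of dimension $h-1$. By Lemma \ref{fork1}\,(1) applied in $\Ac/W$, the set $S_1$ meets exactly two cosets of $W$. By \eqref{coset}, exactly one of them contains more than one point of $S_1$, and by induction it contains $h$ points. So $|S_1|=h+1$. By Lemma \ref{span}\,(2), $S_1$ is the vertex set of a simplex and every root of $Y$ is parallel to an edge. The converse holds by Lemma \ref{slice}\,(3).

(2) By Lemma \ref{fork1}\,(2), for every flat $U\subset Y$ of dimension $h-1$,
\begin{equation}\label{levels}
\text{the image of $S_1$ in $Y/U$ is $\{\pm b\}$ or $\{0,\pm b\}$ for some $b\ne0$.}
\end{equation}
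The polytope $\Pi=\conv S_1$ has dimension $h$, and its facets are parallel to flats. Hence $\Pi=-\Pi$.

Take a chamber $C$ of $\Ac_Y$ and a simple root $\alpha$ of $C$ adjacent to $x_1+s_C$. Delete from $\Gamma(C)$ a leaf of a spanning tree, different from $\alpha$, and let $W$ be the irreducible flat spanned by the remaining simple roots. The coset $s_C+W$ supports $\Pi$, so $s_C\notin W$. It contains two points of $S_1$ because $\alpha\in W$. By \eqref{coset}, the fork $(W,x_1+s_C,x_2+t)$ has exactly one bridge, and $t\notin W$. By (1), $S_1\cap(s_C+W)$ consists of $h$ affinely independent points $e_1,\ldots,e_h$. They form a basis of $Y$.

By \eqref{levels} and the symmetry of $\Pi$, any vertices other than the $\pm e_i$ lie in $W$ and come in opposite pairs. But $W$ contains at most one point of $S_1$ by \eqref{coset}. Thus $\Pi=\conv\{\pm e_1,\ldots,\pm e_h\}$, and its edges show that all $e_i\pm e_j$ are roots. As $h\ge3$, the coordinate hyperplanes of $Y$ are flats. By \eqref{levels}, all coordinates of points of $S_1$ are $0$ or $\pm1$, so $S_1\subseteq\{0,\pm e_1,\ldots,\pm e_h\}$. Now Lemma \ref{span}\,(2) shows that $Y$ is of type $BD$.
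\end{proof}

\subsection{Localizations of classical type}

We first collect some elementary facts.

\begin{lemma}\label{frames}
Let $Y\subset F$ be irreducible flats of dimensions $h\ge5$ and $h+1$, and let $F$ be of type $A$ or $BD$. Let $S$ be the slice of $F$ over $Y$.
\begin{enumerate}
\item If $F$ is of type $A$, then so is $Y$. For each frame $(e_i)$ of $Y$ there is a homothety $\varphi$ of $Y$ with $S=\varphi(\{e_0,\ldots,e_h\})$.
\item If $Y$ is of type $BD$, then so is $F$. For each frame $(e_i)$ of $Y$ there is a homothety $\varphi$ of $Y$ of positive ratio such that $S$ consists of the points $\varphi(\pm e_i)$ and possibly $\varphi(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The roots of $Y$ define a connected graph on a subset of the frame of $F$. A spanning tree shows that $Y$ is of type $A$ or, if $F$ is of type $BD$, is spanned by a part of the frame. The two types exclude each other, since $h(h+1)/2<h(h-1)$. In both cases (1) and (2), the assertion on $S$ is now clear for the frame of $Y$ induced by that of $F$. It remains to compare two frames of $Y$.

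In type $A$, the sets $\{e_i-e_j\mid j\ne i\}$ are the only sets of $h$ roots any two of which span an irreducible line. So two frames are, after renumbering, simplices with parallel corresponding edges. They differ by a homothety.

In type $BD$, up to signs and renumbering, every line is one of
\[ \spn{e_1,e_2},\quad\spn{e_1-e_2,e_2-e_3},\quad\spn{e_1-e_2,e_3-e_4},\quad\spn{e_1,e_2-e_3}. \]
These lie in $h-2$, $2h-5$, $2$ and $1$ irreducible planes of $Y$, respectively. So the lines $\spn{e_i,e_j}$, and hence the axes $\RR e_i$, do not depend on the frame. The roots $e_i\pm e_j$ then determine the frame up to order, signs and a common factor.
\end{proof}

\begin{propo}\label{global}
Let $\Ac$ be irreducible of rank at least seven. If all irreducible flats of dimensions $5$, $6$ and $7$ are of type $A$ or $BD$, then $\Ac$ is classical.
\end{propo}

\begin{proof}
If there is a flat of type $BD$ and dimension at least five, let $Y$ be a maximal one. Otherwise let $Y$ be a maximal flat of type $A$ and dimension at least five. Let $(e_j)_{j\in I}$ be a frame. For $J\subseteq I$, put $\Delta_J:=\{e_j\mid j\in J\}$ in type $A$ and $\Delta_J:=\{\pm e_j\mid j\in J\}$ in type $BD$. Let $Y_J$ be spanned by the differences of the points of $\Delta_J$.

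Suppose that $Y\ne V^*$, and choose an irreducible flat $F\supset Y$ with $\dim F=\dim Y+1$. By Lemma \ref{slice}, some chamber of $\Ac_F$ has exactly one simple root $x$ outside $Y$. It is adjacent to a simple root $\beta$, and $\beta\in Y_{J_0}$ for a set $J_0$ of two indices. Let $S$ be the slice of $F$ over $Y$ defined by $x$. Call $J$ \emph{admissible} if $J_0\subseteq J\subseteq I$ and $\dim Y_J\in\{5,6\}$. Then $F_J:=Y_J+\spn x$ is irreducible. By Lemma \ref{frames} and the choice of $Y$, it has the same type as $Y$, and $S\cap Y_J$ equals $\varphi_J(\Delta_J)$ for a homothety $\varphi_J$ of $Y$, except that in type $BD$ it may also contain $\varphi_J(0)$. In type $BD$ we take the ratio to be positive.

Let $J\subset J'$ be admissible and $\psi:=\varphi_{J'}^{-1}\varphi_J$. In type $A$, $\psi$ maps $\Delta_J$ into $\Delta_{J'}$. Since it preserves directions, it maps each pair $\{e_i,e_j\}\subset\Delta_J$ to itself, so $\psi=1$. In type $BD$, $\psi$ maps $\Delta_J$ into $\Delta_{J'}\cup\{0\}$. It therefore preserves each axis $\RR e_j$ with $j\in J$, and again $\psi=1$. Any two admissible sets are connected by a sequence of inclusions, so all $\varphi_J$ coincide with one map $y\mapsto\lambda y+c$.

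Put $x':=(x+c)/\lambda$. Let $\RS'$ consist of the roots of $Y$, the roots $x'+\Delta_I$, and, in type $BD$, of $x'$ if it is a root. Then $\RS'$ contains all roots of all $F_J$. Two elements of $\RS'$ involve at most four indices of $I$, so they lie in a common $F_J$. Hence $\RS'$ contains all roots on the line through any two of its elements. It also contains the simple roots of one chamber of $\Ac_F$. By \eqref{cross} it contains those of all chambers, so $\RS'$ is the set of all roots of $F$. Thus $F$ has the same type as $Y$, with the frame extended by $-x'$. This contradicts the maximality of $Y$.
\end{proof}

\section{Bounds}\label{sec:bounds}

We begin with the conjecture of Gr\"unbaum and Shephard.

\begin{theor}\label{four}
There is an $M\in\NN$ such that every irreducible simplicial arrangement of rank four has at most $M$ hyperplanes.
\end{theor}

\begin{proof}
Take $\varepsilon,k$ from Proposition \ref{many} and $\delta=\delta(\varepsilon,k)$ from Proposition \ref{rich}. Fix $N\ge4$ so large that the bound in Proposition \ref{few} is smaller than $\delta n$. All these constants are absolute. If $n=|\Ac|$ is sufficiently large, then Propositions \ref{many} and \ref{rich} produce a point $z$ which contradicts Proposition \ref{few}.
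\end{proof}

The passage to higher rank is a standard induction, cf.\ the proof of \cite[Thm.\ 5.10]{MS}.

\begin{theor}\label{main1}
Let $\Ac$ be an irreducible simplicial arrangement of rank $r>3$. In each restriction $\Ac/Z$, a flat of dimension $d\ge1$ has at most $M^{d-1}$ roots. In particular $|\Ac|\le M^{r-1}$, and for each $r$ there are only finitely many combinatorial types of such arrangements.
\end{theor}

\begin{proof}
The case $d=1$ is trivial. Let $L$ be an irreducible line of $\Ac/Z$. If $\Ac/Z$ has rank at least four, then $L$ lies in an irreducible flat of dimension four by Lemma \ref{span}, so $n(L)\le M$. Otherwise choose a flat $Z'\subset Z$ of dimension $r-4$; then $n(L)\le|\Ac/Z'|\le M$. This settles $d=2$.

For $d>2$, fix a root of the given flat. The lines of the flat through this root correspond to the roots of a flat of dimension $d-1$ in a further restriction. By induction there are at most $M^{d-2}$ of them, and each has at most $M$ roots. Finally, the combinatorial type is determined by the set of sign vectors of the faces, and there are finitely many such sets when $|\Ac|$ is bounded.
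\end{proof}

Since $M$ does not depend on the rank, we can now find forks with few bridges. We regard bridges as edges labelled by group elements, as in the geometries of Dowling \cite{Do}.

\begin{propo}\label{localclass}
Let $\Ac$ be an irreducible simplicial arrangement of rank $r\ge M^{16}+8$. Then every irreducible flat $Y$ with $3\le\dim Y\le7$ is of type $A$ or $BD$.
\end{propo}

\begin{proof}
Choose $x_1,\ldots,x_k$ as in Lemma \ref{span}\,(1), so $k\ge M^{16}+1$. Let $G_Y$ be the group of homotheties $y\mapsto\rho y+s$ of $V^*$ with $s\in Y$. For $i\ne j$, the set
\[ E_{i,j}:=\{g\in G_Y\mid x_i-g(x_j)\text{ is a root}\} \]
is in bijection with the set of bridges of the fork $(Y,x_i,x_j)$. It is finite and nonempty.

Assume first that $|XE_{i,j}|>|X|$ for all $i\ne j$ and all finite nonempty $X\subseteq G_Y$. Put $\ell:=M^8$. Then a product of $\ell$ of the sets $E_{i,j}$ has at least $\ell+1$ elements. Since $k\ge2+(\ell+1)(\ell-1)$, the complete graph on $\{1,\ldots,k\}$ contains $\ell+1$ paths $1=i_0,i_1,\ldots,i_\ell=2$ with pairwise disjoint sets of inner vertices. On each path choose elements $g_\nu\in E_{i_{\nu-1},i_\nu}$, in such a way that the $\ell+1$ products $g_1\cdots g_\ell$ are pairwise different. Let $Z$ be spanned by the roots $x_{i_{\nu-1}}-g_\nu(x_{i_\nu})$ with $2\le\nu\le\ell$, for all paths. These roots form a triangular system in the $x_i$ belonging to inner vertices, so $Z\cap(Y+\spn{x_1,x_2})=0$. For each path,
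\[ x_1-g_1(x_{i_1})\equiv x_1-g_1\cdots g_\ell(x_2)\pmod Z. \]
We have found $M^8+1$ roots of $\Ac/Z$ in a flat of dimension at most nine. This contradicts Theorem \ref{main1}.

So $|XE_{i,j}|=|X|$ for some $i,j$ and $X$. Fix $g\in E_{i,j}$. Then $Xg'=Xg$ for all $g'\in E_{i,j}$, so $E_{i,j}g^{-1}$ lies in the finite group $\{\sigma\in G_Y\mid X\sigma=X\}$. A finite subgroup of $G_Y$ contains no nontrivial translation and hence embeds into $\RR^\times$. It is therefore trivial or generated by an involution $y\mapsto2s-y$ with $s\in Y$. Thus either there is only one bridge, or the bridges are $(x_i-s)\pm(g(x_j)-s)$. In the first case we apply Proposition \ref{fork}\,(1). In the second case we apply Proposition \ref{fork}\,(2) to the fork $(Y,x_i-s,g(x_j)-s)$.
\end{proof}

\begin{theor}\label{main2}
For $r\ge M^{16}+8$ there are, up to linear isomorphism, exactly $r+2$ irreducible simplicial arrangements of rank $r$: the arrangement of type $A_r$ and $\Ac_r^0,\ldots,\Ac_r^r$. There are only finitely many combinatorial types of non-classical irreducible simplicial arrangements of rank greater than three.
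\end{theor}

\begin{proof}
By Propositions \ref{localclass} and \ref{global}, an irreducible simplicial arrangement of such a rank is classical. The $r+2$ listed arrangements are irreducible and simplicial (cf.\ \cite[Section 2]{CM}), and they have different numbers of hyperplanes. For the last claim, apply Theorem \ref{main1} to the finitely many remaining ranks.
\end{proof}

\begin{remar}
A bound on the number of roots leaves only finitely many equivalence classes of crystallographic arrangements, as in the last step of \cite{Cu}. So Theorem \ref{main1} contains Theorem \ref{cuntz} for $r>3$. The reflection arrangement of type $H_4$ shows that $M\ge60$, and that of type $E_8$ shows that the threshold in Theorem \ref{main2} cannot be lowered below nine. We do not know whether $60$ and $9$ are the true values.
\end{remar}

\begin{thebibliography}{MS}

\bibitem[Be]{Be} J.~Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica \textbf{3} (1983), 281--297.

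\bibitem[Cu]{Cu} M.~Cuntz, \emph{A bound for crystallographic arrangements}, arXiv:1903.00300.

\bibitem[CH]{CH} M.~Cuntz and I.~Heckenberger, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. \textbf{702} (2015), 77--108.

\bibitem[CM]{CM} M.~Cuntz and P.~M\"ucksch, \emph{Supersolvable simplicial arrangements}, arXiv:1712.01605.

\bibitem[Do]{Do} T.~A. Dowling, \emph{A class of geometric lattices based on finite groups}, J. Combin. Theory Ser. B \textbf{14} (1973), 61--86.

\bibitem[ES]{ES} G.~Elekes and E.~Szab\'o, \emph{On triple lines and cubic curves: the orchard problem revisited}, arXiv:1302.5777.

\bibitem[Ge]{Ge} D.~Geis, \emph{On simplicial arrangements in $\PP^3(\RR)$ with splitting polynomial}, arXiv:1902.11185.

\bibitem[GL]{GL} W.~T. Gowers and J.~Long, \emph{Partial associativity and rough approximate groups}, Geom. Funct. Anal. \textbf{30} (2020), 1583--1647.

\bibitem[GT]{GT} B.~Green and T.~Tao, \emph{On sets defining few ordinary lines}, Discrete Comput. Geom. \textbf{50} (2013), 409--468.

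\bibitem[Gr]{Gr} B.~Gr\"unbaum, \emph{A catalogue of simplicial arrangements in the real projective plane}, Ars Math. Contemp. \textbf{2} (2009), 1--25.

\bibitem[GS]{GS} B.~Gr\"unbaum and G.~C. Shephard, \emph{Simplicial arrangements in projective $3$-space}, Mitt. Math. Sem. Giessen \textbf{166} (1984), 49--101.

\bibitem[MS]{MS} S.~Manecke and R.~Sanyal, \emph{Inscribable fans II: Inscribed zonotopes, simplicial arrangements, and reflection groups}, arXiv:2203.11062.

\bibitem[PT]{PT} D.~Panov and G.~Tahar, \emph{Simplicial arrangements with few double points}, arXiv:2409.01892.

\bibitem[Sa]{Sa} T.~Sanders, \emph{On a non-abelian Balog--Szemer\'edi-type lemma}, J. Aust. Math. Soc. \textbf{89} (2010), 127--132, arXiv:0912.0306.

\bibitem[Si]{Si} T.~S.~R. Silva, \emph{A sporadic simplicial arrangement of $51$ lines}, arXiv:2610.28874.

\bibitem[ST]{ST} E.~Szemer\'edi and W.~T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica \textbf{3} (1983), 381--392.

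\bibitem[Ta]{Ta} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008), 547--594.

\end{thebibliography}

\end{document}
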